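\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Residual finiteness of Artin groups with large triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex*}{Example}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hH}{\widehat{\mathcal{H}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cat}{\mathrm{CAT}}
\DeclareMathOperator{\Sal}{Sal}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}
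\DeclareMathOperator{\St}{St}

\begin{document}

\begin{abstract}
We prove that an Artin group is residually finite whenever no triangle of its presentation graph has an edge labeled $2$. This covers every Artin group of large type and every triangle-free Artin group. It extends a theorem of Goldman, in which the graph must be triangle-free and the Coxeter group must be hyperbolic. We also show that the corresponding pure Artin groups are residually $p$ for every prime $p$, and hence bi-orderable. The finite quotients come from iterated integrals on finite covers of the Salvetti complex. They exist because the profinite completion of the system of walls has a Koszul cohomology algebra.
\end{abstract}

\maketitle

\section{Introduction}

It is not known whether all Artin groups are residually finite, even in dimension $2$. Goldman \cite{Gol24} obtained a broad family of examples by passing to Shephard groups, the quotients of Artin groups by powers of their generators. Her argument uses two features of the presentation graph. It has no triangles, so that the Deligne complex is a $\cat(0)$ cube complex, and its Coxeter group is hyperbolic, so that the Shephard groups are relatively hyperbolic. In this article we remove the second hypothesis, and we allow every triangle whose labels are at least $3$. We now give the definitions and statements.

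A \emph{presentation graph} is a finite simplicial graph $\Gamma$ in which each edge $\{s,t\}$ has an integer label $m_{st}\geq 2$. Its Artin group is
\[
 A_\Gamma=\bigl\langle\, V(\Gamma) \bigm| \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}} \text{ for } \{s,t\}\in E(\Gamma)\,\bigr\rangle .
\]
Adding the relations $s^2=1$ gives the Coxeter group $W_\Gamma$, and the kernel $P_\Gamma$ of $A_\Gamma\to W_\Gamma$ is the \emph{pure Artin group}. We say that $\Gamma$ has \emph{large triangles} if it satisfies
\begin{enumerate}
 \item[(LT)] Every edge contained in a $3$-cycle of $\Gamma$ has label at least $3$.
\end{enumerate}
Such a graph is $2$-dimensional, meaning that no three of its vertices generate a finite subgroup of $W_\Gamma$. Our main result is the following.

\begin{theorem}\label{thm:main}
If $\Gamma$ has large triangles, then $A_\Gamma$ is residually finite.
\end{theorem}

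Recall that $A_\Gamma$ is of \emph{large type} if all labels are at least $3$. Finitely generated residually finite groups are Hopfian, so we obtain:

\begin{corollary}
All Artin groups of large type and all triangle-free Artin groups are residually finite and Hopfian.
\end{corollary}

\begin{ex*}
Theorem~\ref{thm:main} applies to a complete graph of any size with all labels $3$, and to a bipartite graph with arbitrary labels. It also applies to graphs that contain both Euclidean $(3,3,3)$ triangles and $4$-cycles with all labels $2$.
\end{ex*}

The theorem of \cite{Gol24} is the case in which $\Gamma$ has no $3$-cycle and no $4$-cycle with all labels $2$. Jankiewicz \cite{Jan22,Jan23,Jan24} proved residual finiteness for many $2$-dimensional Artin groups, including many on three generators, by splitting them as graphs of free groups. This approach was continued by Jankiewicz--Schreve \cite{JS25} and Meyer \cite{Mey24}. Other known cases include even Artin groups of type FC \cite{BMP19} and the groups considered in \cite{BJP18}. Mangioni and Sisto \cite{MS24} showed that most Artin groups of large and hyperbolic type are Hopfian. They also obtained residual finiteness for that type, conditionally on the residual finiteness of certain hyperbolic groups. We know of no earlier proof covering all large-type or all triangle-free Artin groups.

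We deduce Theorem~\ref{thm:main} from a more precise statement about the pure group. For spherical type, residual nilpotence of pure Artin groups is due to Falk--Randell \cite{FR88} in the case of braids, and to Marin \cite{Mar11} in general.

\begin{theorem}\label{thm:pure}
Suppose $\Gamma$ has large triangles, $p$ is a prime, and $g\in P_\Gamma$ is nontrivial. Then there are a finite index subgroup $A'\leq A_\Gamma$ containing $P_\Gamma$ and a homomorphism from $A'$ to a finite $p$-group that does not kill $g$. In particular, $P_\Gamma$ is residually $p$ for every $p$, and is bi-orderable.
\end{theorem}

Our proof does not use Shephard groups or Dehn filling. It rests on one consequence of (LT): if a wall of the Davis complex misses a polygon, then it also misses some wall through that polygon. We show that this property survives in the profinite completion of $W_\Gamma$. It then forces the cohomology of a tower of finite covers of the Salvetti complex to be a Koszul algebra, and this supplies the finite $p$-quotients.

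Several tools are borrowed. Section~\ref{sec:profinite} uses the canonical completion of Haglund and Wise \cite{HW08,HW10}, in the spirit of Shepherd's imitator \cite{She23}. Its treatment of Euclidean triangles is modeled on Wise's sparse cube complexes \cite{Wis21}. The induction in Section~\ref{sec:koszul} is a version of the Koszul filtrations of Conca, Trung and Valla \cite{CTV01}. Section~\ref{sec:quotients} uses Chen's iterated integrals \cite{Che77}, and Section~\ref{sec:resid} follows Higman's approach to amalgams of $p$-groups \cite{Hig64}.

We do not settle the case of all $2$-dimensional Artin groups. The graphs left out are exactly those containing a triangle with labels $(2,m,n)$, where $1/m+1/n\leq 1/2$. Some of these are treated in \cite{Jan24,JS25,Mey24}. The wall property above fails for all of them, since both walls of the square corresponding to the label $2$ cross the wall of the third generator.

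\subsection{Organization of paper}

Section~\ref{sec:walls} establishes the wall property, and Section~\ref{sec:profinite} transfers it to the profinite completion. In Section~\ref{sec:koszul} we attach an algebra to the profinite walls and prove that it is Koszul. In Section~\ref{sec:quotients} we identify this algebra with cohomology and construct finite quotients. Section~\ref{sec:resid} shows that these quotients detect every element, which proves Theorems~\ref{thm:main} and~\ref{thm:pure}.

\section{Walls in the Davis complex}\label{sec:walls}

\begin{assumption}
From now on $\Gamma$ has large triangles. We write $S=V(\Gamma)$, $W=W_\Gamma$, $A=A_\Gamma$ and $P=P_\Gamma$, and we set $m_{st}=\infty$ if $s\neq t$ are not adjacent. We fix a prime $p$ and put $k=\mathbb F_p$.
\end{assumption}

We begin with some standard facts, for which see \cite{BB05,Dav08}. The Davis complex $\Sigma$ is a $\cat(0)$ complex of dimension at most $2$. Its vertices, which we call \emph{chambers}, are the elements of $W$. Its edges are the cosets $wW_s$, and its \emph{polygons} are the finite cosets $wW_{st}$.

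A \emph{wall} $H$ is the fixed set of a reflection $r_H$. It is a tree, with a vertex on each edge that it crosses and an edge in each polygon that it crosses, and it divides $\Sigma$ into two halves. A $2m$-gon $v$ is crossed by $m$ walls; we call these the walls of $v$ and write $H\in v$. Distinct walls $H,L$ cross if and only if $r_Hr_L$ has finite order. In that case they meet in exactly one point, the center of a polygon.

An edge path is geodesic if and only if it crosses no wall twice. Two geodesics with the same endpoints differ by \emph{polygon moves}, each of which replaces half of the boundary of a polygon by the other half. A nonempty set of chambers is \emph{convex} if it contains all geodesics between its elements, or equivalently if it is an intersection of half-spaces. We identify it with the full subcomplex that it spans. This subcomplex is simply connected, and meets each wall in a possibly empty subtree. Every finite set of chambers lies in a finite convex set.

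A \emph{triangle residue} is a coset $wW_T$, where $T$ is a $3$-cycle of $\Gamma$. It is convex, and if two of the walls crossing it cross each other, they do so inside it. We call it \emph{flat} if all three labels are $3$. Otherwise it is dual to a tiling of the hyperbolic plane.

Walls correspond to positive roots in the Tits representation, where $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. We write $H_s$ for the wall of $\alpha_s$. Distinct walls cross if and only if their roots satisfy $|(\alpha,\beta)|<1$. If one of them separates the chamber $1$ from the other, then $(\alpha,\beta)\geq1$. A positive root is \emph{elementary} if no wall separates $1$ from its wall. By Brink--Howlett \cite{BH93} (see also \cite[\S4.7]{BB05}), the elementary roots form the smallest set that contains the simple roots, and that contains $u\beta$ whenever it contains $\beta$ and $u\in S$ satisfies $-1<(\beta,\alpha_u)<0$.

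\begin{lemma}\label{lem:roots}
Let $\beta$ be a non-simple positive root of a finite subgroup $W_{ab}$, and let $u\in S\setminus\{a,b\}$. Then $(\beta,\alpha_u)\leq-1$. Consequently, every elementary root is simple or is a root of some finite $W_{ab}$.
\end{lemma}

\begin{proof}
We have $\beta=x\alpha_a+y\alpha_b$ with $x,y\geq1$. The inequality is clear if $m_{au}$ or $m_{bu}$ is infinite. Otherwise $\{a,b,u\}$ is a $3$-cycle, and (LT) gives $(\beta,\alpha_u)\leq -x/2-y/2\leq-1$. Hence the simple roots together with the positive roots of the finite groups $W_{ab}$ are closed under the Brink--Howlett operation.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose a wall $H\notin v$ crosses at least two walls of a polygon $v$. Then it crosses exactly two, and $v$ lies in a triangle residue crossed by $H$.
\end{lemma}

\begin{proof}
We induct on the number of walls separating $v$ from $H$. If there are none, put $H'=H$. Otherwise choose such a wall $H'$ that is not itself separated from $v$ by a wall. Every wall of $v$ that crosses $H$ also crosses $H'$.

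Translate so that $v=W_{st}$ and $1$ is a chamber of $v$ nearest to $H'$. The positive root $\beta$ of $H'$ then satisfies $(\beta,\alpha_s)\le 0$ and $(\beta,\alpha_t)\leq0$. So no wall of $v$ separates $1$ from $H'$. By the choice of $H'$ no other wall does either, and thus $\beta$ is elementary.

If $(\beta,\alpha_s)\leq-1$, then $(\beta,\alpha)\leq-1$ for every positive root $\alpha\neq\alpha_t$ of $W_{st}$, and $H'$ crosses at most one wall of $v$. So $(\beta,\alpha_s)>-1$, and likewise $(\beta,\alpha_t)>-1$. Since $H'\notin v$, Lemma~\ref{lem:roots} shows that $\beta=\alpha_u$ for some $u$ such that $\{s,t,u\}$ is a $3$-cycle. The same lemma shows that $H_s$ and $H_t$ are the only walls of $v$ crossing $H'=H_u$. This proves the first assertion, and also the second when $H=H_u$.

Suppose that $H\neq H_u$, so that $H_u$ separates $v$ from $H$. Let $v'=W_{su}$. The geodesic in $H_s$ from $v$ to the point $H\cap H_s$ passes through $v'$. Since $m_{su}\geq3$, there is a wall $B\in v'$ with a non-simple root. This wall separates $v$ from $H\cap H_s$. By Lemma~\ref{lem:roots} it misses $H_t$, so it does not separate $v$ from $H\cap H_t$. Hence $B$ crosses $H$, and so $H$ crosses two walls of $v'$. Also $H\notin v'$, because $H$ misses $H_u$.

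A wall separating $v'$ from $H$ crosses $H_s$ between $v'$ and $H$. It therefore separates $v$ from $H$, and it is not $H_u$. By induction, the root $\gamma$ of $H$ is supported on a $3$-cycle $\{s,u,r\}$. Symmetrically, it is supported on a $3$-cycle $\{t,u,r'\}$. If $\gamma$ were not supported on $\{s,t,u\}$, we would have $r=r'$, and $\gamma$ would be supported on $\{u,r\}$. Then $H$ would meet $H_u$, which is false. So $H$ crosses the residue $W_{\{s,t,u\}}$.
\end{proof}

A polygon in a triangle residue has at least three walls. This gives the wall property from the introduction.

\begin{cor}\label{cor:wall}
If $H\notin v$, then some wall of $v$ misses $H$. Consequently, if every wall of $v$ crosses a convex set $C$, then $v\subseteq C$.
\end{cor}

\begin{proof}
The first statement follows from Lemma~\ref{lem:two}. For the second, suppose that a chamber of $v$ lies outside $C$. Some wall $H$ separates it from $C$. As $H$ does not cross $C$, we have $H\notin v$. So $H$ separates $v$ from $C$, and every wall of $v$ crosses $H$, a contradiction.
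\end{proof}

A \emph{clique} is a set of pairwise crossing walls. The next lemma is in the spirit of the work of Caprace and M\"uhlherr \cite{CM05} on general Coxeter groups.

\begin{lemma}\label{lem:cliques}
Apart from triples of walls crossing a common flat residue, there are only finitely many $W$-orbits of cliques.
\end{lemma}

\begin{proof}
Let $H_1,H_2,H_3$ belong to a clique that is not such a triple, and let $v_{ij}$ be the polygon containing $H_i\cap H_j$. It suffices to bound the distance from $v_{12}$ to $v_{13}$, since then all walls of the clique pass near $v_{12}$. We may assume $v_{12}\neq v_{13}$. By Lemma~\ref{lem:two}, the three walls cross a triangle residue $E$. If $E$ is not flat, they bound a hyperbolic triangle whose angles belong to a fixed finite set, and this gives the bound.

If $E$ is flat, the clique contains a fourth wall $M$. It does not cross $E$, since otherwise it would be parallel to one of the $H_i$. By Lemma~\ref{lem:two}, there are triangle residues $E_2\supseteq v_{12}$ and $E_3\supseteq v_{13}$ crossed by $M$. Both contain the point $M\cap H_1$. The subtrees $E\cap H_1$, $E_2\cap H_1$ and $E_3\cap H_1$ of $H_1$ meet pairwise, so they have a common point. Since $E\cap E_2=v_{12}$ and $E\cap E_3=v_{13}$, these two polygons meet.
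\end{proof}

\section{Profinite walls}\label{sec:profinite}

The group $W$ is linear, so it is residually finite and virtually torsion-free. Throughout, $N$ denotes a torsion-free normal subgroup of finite index in $W$. Let $\cH$ be the set of walls, and let $\hH=\varprojlim_N N\backslash\cH$ be the space of \emph{profinite walls}. Profinite chambers and polygons are defined in the same way. Each of these objects is a translate of an ordinary one by an element of the profinite completion $\widehat W$, and the ordinary objects embed in the profinite ones.

A profinite $2m$-gon has $m$ profinite walls. We say that two distinct profinite walls \emph{cross} if they belong to a common profinite polygon. For ordinary walls this agrees with the usual notion, since it forces $r_Hr_L$ to have finite order. The goal of this section is to prove that the basic incidence properties of walls persist in $\hH$.

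\subsection{Closing the cusps}

Let $X$ be the $\cat(0)$ cube complex dual to the walls of $\Sigma$. It is locally finite and finite-dimensional \cite{NR03}. Its vertices are consistent choices of a side of each wall, and the chambers are among them. Its hyperplanes are the walls, with the same crossing relation, and its maximal cubes correspond bijectively to the maximal cliques. We say that a wall is \emph{adjacent} to a vertex of $X$ if it is dual to an edge at that vertex. The chambers of a polygon $v$ lie in a cube dual to the walls of $v$.

The action on $X$ is not cocompact if there are flat residues. Identify a flat residue $E$ with the plane $x_1+x_2+x_3=0$ in $\mathbb R^3$, with walls $x_i=j$ for $j\in\Z$. Let $X_E$ be the convex hull of $E$ in $X$. It is a copy of $\mathbb R^3$ with vertex set $(\frac12+\Z)^3$. Define the \emph{height} on $X_E$ by $h=x_1+x_2+x_3$. The chambers of $E$ have height $\pm\frac12$, and the stabilizer of $E$ preserves $|h|$. Every chamber of $\Sigma$ lies on the same side of each wall of $E$ as some fixed chamber of $E$, namely its projection. So every chamber is separated from a vertex $x\in X_E$ by at least $|h(x)|-\frac12$ walls of $E$.

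Fix a large number $\rho$, and call a vertex $x\in X_E$ a \emph{cusp vertex of $E$} if $|h(x)|>\rho$.

\begin{lemma}\label{lem:cusp}
If $\rho$ is large enough, then a cusp vertex of $E$ lies in no other $X_{E'}$, and all edges at it lie in $X_E$. The non-cusp vertices form finitely many $W$-orbits, and they include the vertices of the cubes of all polygons.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cliques}, the maximal cubes not contained in any $X_E$ form finitely many orbits. So these cubes, and the cubes of the polygons, lie within bounded distance of the chambers. For large $\rho$ they contain no cusp vertex.

Suppose that a cusp vertex $x$ of $E$ lies in $X_{E'}$, where $E'\neq E$. The walls separating $x$ from a chamber of $E'$ all cross $E'$, and at least $\rho-\frac12$ of them cross $E$. The stabilizers of $E$ and $E'$ are distinct parabolic subgroups of rank $3$, since a stabilizer determines the polygons of its residue. Their intersection is therefore a proper parabolic subgroup of each, and contains at most three reflections. This is a contradiction for large $\rho$.

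Finally, the stabilizer of $E$ has finitely many orbits on the vertices of $X_E$ with $|h|\leq\rho$.
\end{proof}

Let $\ell$ be the least common multiple of the labels of $\Gamma$. We call $N$ \emph{deep} if the following hold.
\begin{enumerate}
\item[(D1)] No element of $N$ interchanges the two sides of a wall.
\item[(D2)] If disjoint walls $H,L$ are adjacent to a common vertex of $X$, then $(r_Hr_L)^\ell\notin N$.
\end{enumerate}
Condition (D1) holds if $N$ acts trivially in the Tits representation reduced modulo $3$, since no root is congruent to its negative. By Lemma~\ref{lem:cusp}, the pairs in (D2) form finitely many orbits, and for each of them $r_Hr_L$ has infinite order. So every sufficiently small $N$ is deep.

Fix a deep $N$. The \emph{color} of a wall or profinite wall $H$ is the image of $r_H$ in $W/N$. Two colors $c,d$ are \emph{compatible} if $(cd)^\ell=1$. Crossing walls have compatible colors, and these colors are distinct because $N$ is torsion-free. By (D2),
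\begin{equation}\label{eq:special}
\text{\emph{distinct walls adjacent to a vertex of $X$ cross if their colors are compatible.}}
\end{equation}
In particular, such walls never have the same color.

Let $R$ be the right-angled Coxeter group generated by the colors, in which compatible colors commute. For a vertex $x$ of $X$, let $xc$ be the other endpoint of the edge of color $c$ at $x$. If there is no such edge, put $xc=x$. By \eqref{eq:special}, compatible edges at a vertex span a square, so this defines a right action of $R$. If $x$ is adjacent to a wall $H$ and $c$ is compatible with the color of $H$, then $xc$ is also adjacent to $H$.

We now build a finite version of this action. Choose an even integer $\lambda>2\rho+10$ such that, for every flat residue $E$, the translations of $X_E$ by the vectors of height $0$ in $\lambda\Z^3$ are induced by elements of $N$. Then all translations in $\lambda\Z^3$ preserve the colors of the edges of $X_E$. Let $X_\lambda$ consist of the non-cusp vertices and the cusp vertices with $|h|<\lambda/2$. The set $\Omega=N\backslash X_\lambda$ is finite.

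Let $q\colon X_\lambda\to\Omega$ be the quotient map. Extend $q$ to a vertex of $X_E$ outside $X_\lambda$ by first translating it into $X_\lambda$ by a vector in $\lambda\Z^3$. The extension is well defined and $N$-invariant, and on each $X_E$ it is $\lambda\Z^3$-invariant.

\begin{lemma}\label{lem:action}
The formula $q(x)c=q(xc)$, for $x\in X_\lambda$, defines an action of $R$ on $\Omega$.
\end{lemma}

\begin{proof}
The formula is well defined since $N$ preserves colors. It remains valid for a cusp vertex $x$ with $\lambda/2<|h(x)|<\lambda-\rho$. Indeed, the translate of $x$ in $X_\lambda$ is again a cusp vertex, and the translation matches up the edges at these two vertices and their colors. So the formula holds along every path of length at most $4$ that starts in $X_\lambda$. The defining relators of $R$ have length at most $4$, and they act trivially on $X$. Hence they act trivially on $\Omega$.
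\end{proof}

\subsection{Incidence in the completion}

For chambers $a,b$, let $\phi(a,b)\in R$ be the product of the colors along an edge path from $a$ to $b$ in $\Sigma$. This is independent of the path, since the colors in a polygon commute and each occurs twice. We have $\phi(1,nw)=\phi(1,n)\phi(1,w)$ for $n\in N$ and $w \in W$. So $\phi$ extends continuously to profinite chambers, with values in $\widehat R$. The action on $\Omega$ extends to $\widehat R$, and for all profinite chambers
\[
 q(b)=q(a)\,\phi(a,b),\qquad \phi(a,b)\phi(b,b')=\phi(a,b').
\]

For a set $J$ of colors, let $\overline R_J\leq\widehat R$ be the closed subgroup generated by $J$. Killing the other colors gives a continuous retraction $\pi_J\colon\widehat R\to\overline R_J$, and $\pi_J(\overline R_{J'})=\overline R_{J\cap J'}$. Let $\St(H)$ be the set of colors compatible with the color of $H$. Two ordinary chambers in polygons crossed by $H$ are joined by a path that stays in the polygons and edges crossed by $H$. By continuity,
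\begin{equation}\label{eq:carrier}
\phi(a,b)\in\overline R_{\St(H)}
\end{equation}
whenever $a$ and $b$ lie in profinite polygons that have the profinite wall $H$ in common.

\begin{prop}\label{prop:unique}
Two distinct profinite walls belong to at most one profinite polygon.
\end{prop}

\begin{proof}
Suppose $L\ne M$ belong to both $v$ and $v'$. After translating, $v$ is ordinary. Choose chambers $a\in v$ and $b\in v'$. Let $Z$ be the set of vertices of $X$ adjacent to both $L$ and $M$. It contains $a$. It contains only finitely many chambers, because $X$ is locally finite and the stabilizer of the pair $(L,M)$ is finite.

Fix a deep $N$ and put $J=\St(L)\cap\St(M)$. By \eqref{eq:carrier}, the element $\phi(a,b)$ lies in $\overline R_{\St(L)}$ and is fixed by $\pi_{\St(M)}$. So it lies in $\overline R_J$.

The set $Z$ is invariant under the colors in $J$. If $x\in Z\setminus X_\lambda$, then $x$ is a cusp vertex of some $E$, and $L,M$ are walls of $E$ in two different directions. Translating $x$ in the third direction by a multiple of $\lambda$ gives a vertex of $Z\cap X_\lambda$ with the same image under $q$. Thus $q(Z)=q(Z\cap X_\lambda)$, and this set is invariant under $\overline R_J$. It therefore contains $q(b)=q(a)\phi(a,b)$.

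This means that $b$ is congruent modulo $N$ to one of the finitely many chambers in $Z$. Since this holds for every deep $N$, the chamber $b$ is ordinary. Hence $v'$ is ordinary, and $v'=v$.
\end{proof}

\begin{prop}\label{prop:wall}
If $v$ is a profinite polygon and $M\notin v$ is a profinite wall, then some wall of $v$ does not cross $M$.
\end{prop}

\begin{proof}
We may assume that $v$ is ordinary, with walls $L_1,\dots,L_m$. Suppose that they all cross $M$. Fix a deep $N$ and put $J=\bigcap_i\St(L_i)$. The color $c$ of $M$ lies in $J$, and is not the color of any $L_i$.

Let $Q\subseteq X_\lambda$ be the vertex set of the cube of $v$. Consider a wall adjacent to a vertex of $Q$ whose color lies in $J$. By \eqref{eq:special} it crosses or equals each $L_i$, so by Corollary~\ref{cor:wall} it is one of the $L_i$. Therefore $q(Q)$ is invariant under $\overline R_J$, and $c$ fixes $q(Q)$ pointwise.

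Choose a chamber $a\in v$, and chambers $b_i$ in profinite polygons containing both $L_i$ and $M$. Put $g_i=\phi(a,b_i)$. By \eqref{eq:carrier}, we have $g_i\in\overline R_{\St(L_i)}$, and all the $g_i$ lie in the coset $\Xi=g_1\overline R_{\St(M)}$. The retraction $\pi_{\St(L_i)}$ fixes $g_i$ and maps $\overline R_{\St(M)}$ into itself, so it maps $\Xi$ into itself. Applying these retractions in turn to $g_1$ gives an element $g\in\Xi\cap\overline R_J$.

The point $y=q(a)g$ lies in $q(Q)$, so $c$ fixes it. It also lies in $q(b_1)\overline R_{\St(M)}$. Since $c$ commutes with $\overline R_{\St(M)}$, it follows that $c$ fixes $q(b_1)$. But $q(b_1)=q(b)$ for an ordinary chamber $b$ adjacent to a wall of color $c$. An element of $N$ taking $b$ to $bc$ would reverse the unique edge of color $c$ at $b$. This contradicts (D1).
\end{proof}

\subsection{Cohomology of the finite quotients}

Let $\cW$ be the disjoint union of all walls of $\Sigma$, so that $N\backslash\cW$ is a finite graph. The first half of the next proposition is a case of the goodness of Coxeter groups, for which see \cite[Prop.~3.6]{HMV25}. We give a direct proof of both halves.

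\begin{prop}\label{prop:die}
For $i>0$ we have $\varinjlim_N H^i(N\backslash\Sigma;k)=0$ and $\varinjlim_N H^i(N\backslash\cW;k)=0$.
\end{prop}

\begin{proof}
A class in $H^1(N\backslash\Sigma;k)=\mathrm{Hom}(N,k)$ vanishes on a subgroup of finite index. This handles $H^1$ of $\Sigma$.

Let $N$ be deep, and use (D1) to co-orient the walls $N$-invariantly. Let $\chi$ be a $1$-cochain on the component of $N\backslash\cW$ given by a wall $L$. In each profinite polygon $v$ containing $L$, let $B_v$ be the wall other than $L$ whose color comes first in some fixed order. The co-orientation of $B_v$ orients the edge of $L$ in $v$, so we may speak of $\chi(v)\in k$.

By Proposition~\ref{prop:unique}, the compact space of pairs $(v,B)$ with $L,B\in v$ and $B\neq L$ embeds in $\hH\setminus\{L\}$ by $(v,B)\mapsto B$. So there is a locally constant function $f$ on $\hH$ with $f(B_v)=\chi(v)$ for all these $v$, which vanishes on their other walls and on $L$. It is invariant under some deep $N'\leq N$. Assigning $f(H)$ to each edge that crosses $H$ in the positive direction defines a $1$-cocycle on $N'\backslash\Sigma$. Its restriction to the image of $L$ represents the pullback of $\chi$. By the first paragraph, it becomes trivial for some smaller $N''$. As $N''$ is normal, $\chi$ becomes trivial on every component of $N''\backslash\cW$ above the given one. This proves the statement for $\cW$.

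Finally, each vertex of $\cW$ lies on an edge of $\Sigma$, and each edge of $\cW$ lies in a polygon. With signs given by the co-orientations, this defines the Gysin map $H^1(N\backslash\cW;k)\to H^2(N\backslash\Sigma;k)$. It commutes with passage to covers, and it is onto because every polygon is crossed by a wall. So the limit of the groups $H^2(N\backslash\Sigma;k)$ vanishes as well.
\end{proof}

\section{A Koszul algebra}\label{sec:koszul}

In this section all walls and polygons are profinite. For a profinite space $Y$, let $\Fun(Y)$ be the space of locally constant functions $Y\to k$. If $Y\subseteq\hH$, we write $v\subseteq Y$ to mean that all walls of $v$ lie in $Y$.

\begin{defn}
Let $Y\subseteq\hH$ be closed. The graded algebra $\cO(Y)$ has $\cO^0(Y)=k$, $\cO^1(Y)=\Fun(Y)$, and $\cO^i(Y)=0$ for $i\geq3$. The space $\cO^2(Y)$ consists of the locally constant functions $\xi(v,H)$ of pairs with $H\in v\subseteq Y$ such that $\sum_{H\in v}\xi(v,H)=0$ for each $v$. The product of $f,g\in\cO^1(Y)$ is
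\begin{equation}\label{eq:product}
 (fg)(v,H)=f(H)g(v)-f(v)g(H),\qquad\text{where } f(v)=\sum_{B\in v}f(B).
\end{equation}
\end{defn}

Locally constant functions extend from closed subsets of profinite spaces, and the walls of a polygon are distinguished by their colors. It follows that for closed sets $Y\subseteq Z$, the restriction map $\cO(Z)\to\cO(Y)$ is a surjection of algebras. By compactness, $\cO(Y)$ is the direct limit of the algebras $\cO(Y')$, where $Y'$ runs over the clopen neighborhoods of $Y$ in $Z$. Note also that $\cO(\varnothing)=k$.

\begin{prop}\label{prop:linear}
For closed sets $Y\subseteq Z\subseteq\hH$ and $i\geq0$, the graded space $\Tor_i^{\cO(Z)}(\cO(Y),k)$ is concentrated in degree $i$.
\end{prop}

\begin{proof}
Fix $Z$, and abbreviate $\Tor_i^{\cO(Z)}(-,k)$ to $T_i(-)$. We induct on $i$, for all $Y$ at once. The case $i=0$ holds because restriction is onto. Let $i\geq1$. Since $T_i$ commutes with direct limits, we may assume that $Y$ is clopen in $Z$.

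Fix a deep $N$. By adding one color at a time, we obtain clopen sets $Y=Y_0\subseteq\dots\subseteq Y_r=Z$ such that each $Y_j\setminus Y_{j-1}$ consists of walls of a single color. Let $J_j$ be the kernel of $\cO(Y_j)\to\cO(Y_{j-1})$. There are exact sequences
\[
 T_i(\cO(Y_j))\longrightarrow T_i(\cO(Y_{j-1}))\longrightarrow T_{i-1}(J_j),
\]
and $T_i(\cO(Y_r))=0$. So it suffices to show that $T_{i-1}(J_j)$ is concentrated in degree $i$.

Put $U=Y_j\setminus Y_{j-1}$ and $J=J_j$. In degree $1$ we have $J^1=\Fun(U)$. The space $J^2$ consists of the functions supported on the polygons $v\subseteq Y_j$ that have a wall $u\in U$. This wall is unique, since the walls of $v$ have distinct colors. Such a function is freely determined by its values at the pairs $(v,H)$ with $H\neq u$. By Proposition~\ref{prop:unique}, the map $(v,H)\mapsto(u,H)$ is injective. It is therefore a homeomorphism onto a closed set $\Lambda\subseteq U\times Z$, and $J^2=\Fun(\Lambda)$. By \eqref{eq:product}, the product of $g\in\cO^1(Z)$ and $f\in J^1$ is the function
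\[
 (u,H)\longmapsto f(u)g(H).
\]

The ring $\Fun(U)$ acts on $J$ by multiplication in the variable $u$, and this commutes with the action of $\cO(Z)$. The localization of $J$ at a point $u\in U$ is $k\oplus\Fun(Z_u)$, in degrees $1$ and $2$, where $Z_u=\{H:(u,H)\in\Lambda\}$. Every wall in the closed set $Z_u$ crosses $u$. So by Proposition~\ref{prop:wall}, there is no polygon $v\subseteq Z_u$, and $\cO^2(Z_u)=0$. Thus the localization is the module $\cO(Z_u)$, shifted up by one degree.

Localization commutes with $T_{i-1}$. By induction, every localization of the $\Fun(U)$-module $T_{i-1}(J)$ is concentrated in degree $i$. Hence so is $T_{i-1}(J)$.
\end{proof}

Taking $Y=\varnothing$ shows that every $\cO(Z)$ is Koszul, that is, $\Tor_n^{\cO(Z)}(k,k)$ is concentrated in degree $n$. The bar complex identifies this space with the subspace $K_n(Z)\subseteq\cO^1(Z)^{\otimes n}=\Fun(Z^n)$ killed by multiplication of each two consecutive factors. By \eqref{eq:product}, $K_n(Z)$ consists of the functions $\omega$ such that
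\begin{equation}\label{eq:K}
 \sum_{B\in v}\omega(\dots,H,B,\dots)=\sum_{B\in v}\omega(\dots,B,H,\dots)
\end{equation}
for all $H\in v\subseteq Z$ and every pair of consecutive positions.

\begin{cor}\label{cor:onto}
For every closed $Y\subseteq\hH$, the restriction map $K_n(\hH)\to K_n(Y)$ is onto.
\end{cor}

\begin{proof}
Write $\cO=\cO(\hH)$, and consider the change of rings spectral sequence
\[
 E^2_{i,j}=\Tor_i^{\cO(Y)}\bigl(k,\Tor_j^{\cO}(\cO(Y),k)\bigr)\Longrightarrow\Tor^{\cO}_{i+j}(k,k).
\]
By Proposition~\ref{prop:linear}, the inner module is concentrated in degree $j$, so it is a sum of shifted copies of $k$. As $\cO(Y)$ is Koszul, $E^2_{i,j}$ is concentrated in degree $i+j$. The differentials preserve this degree and lower $i+j$, so they vanish. Therefore the edge map onto $E^2_{n,0}=K_n(Y)$, which is the restriction map, is surjective.
\end{proof}

\section{Finite $p$-quotients}\label{sec:quotients}

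We now return to the Artin group. For a convex set $C\subseteq\Sigma$, the \emph{Salvetti complex} $\Sal(C)$ has the chambers of $C$ as its vertices, and two oppositely directed edges for each edge of $C$. For each polygon $v\subseteq C$ and each chamber $x\in v$, it has a $2$-cell attached along the two directed geodesics from $x$ to the opposite chamber of $v$. We write $P_C=\pi_1\Sal(C)$.

The group $W$ acts freely on $\Sal(\Sigma)$, and the quotient is the presentation complex of $A$. It is aspherical because $\Gamma$ is $2$-dimensional \cite{CD95a,CD95b}. So $P_\Sigma=P$, and $N\backslash\Sal(\Sigma)$ is a classifying space for the preimage $A_N\leq A$ of $N$.

The two directed edges over an edge dual to a wall $H$ form a loop, called a \emph{meridian} of $H$. If $v$ is a $2m$-gon, then $\Sal(v)$ is homotopy equivalent to the complement of $m$ lines through the origin in $\mathbb C^2$ \cite{Sal87}. This is homotopy equivalent to the product of a circle $z_v$ and a wedge of $m-1$ circles. The group $H_1(\Sal(v))$ has a basis consisting of one meridian class $\mu_H$ for each $H\in v$, and $z_v=\sum_{H\in v}\mu_H$. The group $H_2(\Sal(v))$ is generated by the tori $\mu_H\times z_v$, subject only to the relation that their sum is zero.

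\begin{prop}\label{prop:cohomology}
Evaluation on the classes $\mu_H$ and $\mu_H\times z_v$ gives an isomorphism of algebras $\varinjlim_N H^*(A_N;k)\cong\cO(\hH)$.
\end{prop}

\begin{proof}
The complex $\Sal(\Sigma)$ is the union of the subcomplexes $\Sal(\tau)$, where $\tau$ runs over the cells of $\Sigma$. This family is closed under nonempty intersections, and $N$ permutes it freely. So there is a Mayer--Vietoris spectral sequence, natural in $N$,
\[
 E_2^{i,j}=H^i(N\backslash\Sigma;\mathcal F^j)\Longrightarrow H^{i+j}(A_N;k),\qquad \mathcal F^j(\tau)=H^j(\Sal(\tau);k).
\]
The coefficient system $\mathcal F^0$ is constant. The space $\mathcal F^1(\tau)$ consists of the functions on the walls crossing $\tau$, so $E_2^{i,1}=H^i(N\backslash\cW;k)$. The system $\mathcal F^2$ is supported on the centers of the polygons, so $E_2^{i,2}=0$ for $i>0$.

By Proposition~\ref{prop:die}, only the column $i=0$ survives in the direct limit. Now $E_2^{0,1}$ is the space of $N$-invariant functions on the walls. Similarly, $E_2^{0,2}$ is the space of $N$-invariant functions of pairs $(v,H)$ that sum to zero on each polygon. Their limits are $\cO^1(\hH)$ and $\cO^2(\hH)$. Evaluating a cup product on the torus $\mu_H\times z_v$ gives \eqref{eq:product}.
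\end{proof}

For a group $G$, let $I_G$ be the augmentation ideal of $k[G]$. The next lemma is the standard construction of iterated integrals from the bar complex. The Koszul property removes the obstructions to it.

\begin{lemma}\label{lem:integral}
Let $n\geq1$ and $\omega\in K_n(\hH)$. There are a subgroup $N$ and a linear map $\Phi\colon k[A_N]\to k$, vanishing on $I_{A_N}^{n+1}$, such that
\[
 \Phi\bigl((g_1-1)\cdots(g_n-1)\bigr)=\omega(H_1,\dots,H_n)
\]
whenever each $g_i\in P$ is conjugate in $P$ to a meridian of $H_i$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the direct limit of the algebras of normalized inhomogeneous $k$-cochains of the groups $A_N$. Then $\mathcal C^0=k$ and $H^*(\mathcal C)=\cO(\hH)$. Filter the bar construction of $\mathcal C$ by tensor length. The second page of the resulting spectral sequence is $\Tor^{\cO(\hH)}(k,k)$, where the part of $\Tor_i$ of degree $j$ has total degree $j-i$. Since $\cO(\hH)$ is Koszul, this page lies in total degree $0$, and the spectral sequence degenerates. So there is a cocycle
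\[
 \widetilde\omega=\omega_1+\dots+\omega_n,\qquad \omega_j\in(\mathcal C^1)^{\otimes j},\quad \omega_n=\omega.
\]
Here we view $\cO^1(\hH)$ as the space of $1$-cocycles in $\mathcal C$. The cocycle condition says that $\widetilde\omega$ is killed by the operator
\[
 a_1\otimes\dots\otimes a_j\longmapsto\sum_i(\cdots\otimes da_i\otimes\cdots)+\sum_i(\cdots\otimes(a_i\smile a_{i+1})\otimes\cdots),
\]
where $da(g,g')=a(g)-a(gg')+a(g')$. Only finitely many cochains are involved, so they are all defined, and this identity holds, on a single group $A_N$.

Pair tensors with finite sequences in $A_N$ by the rule
\[
 \langle a_1\otimes\dots\otimes a_j,\,(g_1,\dots,g_r)\rangle=\sum_{i_1<\dots<i_j}a_1(g_{i_1})\cdots a_j(g_{i_j}).
\]
Suppose we replace two consecutive entries $g,g'$ of the sequence by $gg'$. The resulting decrease in the pairing is obtained by applying the operator above, evaluating the $2$-cochain on $(g,g')$, and pairing the factors before and after it with the entries before and after $g,g'$. For $\widetilde\omega$ this is zero. So $\langle\widetilde\omega,(g_1,\dots,g_r)\rangle$ depends only on the product $g_1\cdots g_r$. Call it $\Phi(g_1\cdots g_r)$, and extend $\Phi$ linearly.

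By inclusion--exclusion, $\Phi((g_1-1)\cdots(g_r-1))$ equals $\omega_r(g_1,\dots,g_r)$ for $1\le r\leq n$, and equals $0$ for $r=n+1$. This gives both assertions.
\end{proof}

Let $D_n(G)=\{g\in G: g-1\in I_G^n\}$ be the Zassenhaus filtration. If $G$ is finitely generated, then each $G/D_n(G)$ is a finite $p$-group, and the subgroups $D_n(G)$ form a neighborhood basis of $1$ in the pro-$p$ topology.

\begin{prop}\label{prop:strict}
Let $C$ be a finite convex set and let $n\geq1$. Then, for all sufficiently small $N$, the map $P_C/D_n(P_C)\to A_N/D_n(A_N)$ is injective. Consequently, $P_{C'}/D_n(P_{C'})\to P_C/D_n(P_C)$ is injective for every convex $C'\subseteq C$.
\end{prop}

\begin{proof}
Put $I=I_{P_C}$. It suffices to show, for each $j\geq1$, that $I^j/I^{j+1}$ injects into $I_{A_N}^j/I_{A_N}^{j+1}$ for small $N$. This space is finite-dimensional, so it suffices to extend any given functional $\psi$ on it to $I_{A_N}^j/I_{A_N}^{j+1}$ for some $N$.

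Let $Y$ be the finite set of walls crossing $C$. Since $C$ is simply connected, $P_C$ is normally generated by meridians. The meridians of a wall $H\in Y$ are homologous in $\Sal(C)$, because $H\cap C$ is connected. So their classes $\mu_H$ span $I/I^2=H_1(P_C;k)$, and the products of $j$ of them span $I^j/I^{j+1}$. Define
\[
 \omega_\psi(H_1,\dots,H_j)=\psi(\mu_{H_1}\cdots\mu_{H_j}).
\]

We claim that $\omega_\psi\in K_j(Y)$. Let $v$ be a profinite polygon whose walls lie in $Y$. Two of its walls are ordinary walls that cross, so $v$ is ordinary by Proposition~\ref{prop:unique}. By Corollary~\ref{cor:wall}, it lies in $C$. The element $z_v$ is central in $P_v$. So for each $H\in v$, the class $\mu_H$ commutes with $\sum_{B\in v}\mu_B$ in the graded algebra $\bigoplus_i I^i/I^{i+1}$. This gives \eqref{eq:K}, and proves the claim.

By Corollary~\ref{cor:onto}, $\omega_\psi$ is the restriction of some $\omega\in K_j(\hH)$. The functional $\Phi$ of Lemma~\ref{lem:integral} then extends $\psi$. For the last assertion, apply the first to $C'$, and note that $P_{C'}\to A_N$ factors through $P_C$.
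\end{proof}

\section{Residual finiteness}\label{sec:resid}

It remains to show that the groups $P_C$ are residually $p$. We do this by cutting them along walls. Suppose that a wall $H$ divides a finite convex set $C$ into the convex sets $C_+$ and $C_-$.

\begin{lemma}\label{lem:split}
There are convex sets $T_\pm\subseteq C_\pm$ with the following property. The complex $\Sal(C)$ is a graph of spaces with the two vertex spaces $\Sal(C_\pm)$ and two edge spaces joining them. Each edge space is attached to $\Sal(C_\pm)$ by a homotopy equivalence onto $\Sal(T_\pm)$.
\end{lemma}

\begin{proof}
Take the union of the edges and polygons of $C$ crossed by $H$, and let $T_\pm$ be its intersection with $C_\pm$. This is a copy of the tree $H\cap C$, in which the edge lying in a $2m$-gon is replaced by an arc with $m-1$ edges. Indeed, distinct edges of these arcs are dual to distinct walls, because a wall meets $H$ in at most one polygon. It follows that every reduced path in this tree is geodesic, so the tree embeds.

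All walls dual to edges of $T_\pm$ cross $H$. By Corollary~\ref{cor:wall}, no polygon move applies to a reduced path in $T_\pm$. Such a path is therefore the only geodesic between its endpoints, and $T_\pm$ is convex. The complex $\Sal(T_\pm)$ is this tree with every edge doubled.

Consider the directed edges of $\Sal(C)$ that cross $H$ from $C_-$ to $C_+$, together with the $2$-cells that cross $H$ and have their source in $C_-$. Each of these $2$-cells is a band with two of these edges as its sides. So their union has the form $G\times[0,1]$, where the graph $G$ is obtained from $H\cap C$ by replacing the edge in each $2m$-gon by $m$ parallel edges. Let $x_1,\dots,x_m$ be the arc of such a polygon in $T_-$. The $j$th parallel edge is attached along the path
\[
 x_1\leftarrow\dots\leftarrow x_j\rightarrow\dots\rightarrow x_m .
\]
The $j$th and $(j+1)$st paths differ only in which of the two edges over $\{x_j,x_{j+1}\}$ they use. So the $m$ parallel edges map to the doubled arc by a homotopy equivalence. These pieces are glued along the tree $H\cap C$ in the same pattern on both sides, and hence $G\to\Sal(T_-)$ is a homotopy equivalence. The same argument, with sinks in place of sources, applies to $G\to\Sal(T_+)$. The cells crossing $H$ in the other direction give the second edge space.
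\end{proof}

\begin{prop}\label{prop:resp}
Let $C'\subseteq C$ be finite convex sets. Then $P_C$ is residually $p$, and $P_{C'}\to P_C$ is injective with image closed in the pro-$p$ topology.
\end{prop}

\begin{proof}
We induct on $|C|$, the case $|C|=1$ being trivial. The first assertion is the second one for a single chamber $C'$, so it suffices to treat $C'\neq C$. Choose a wall $H$ crossing $C$ such that $C'\subseteq C_-$. Write $G=P_C$ and $G_\pm=P_{C_\pm}$. By induction, the groups $P_{T_\pm}$ of Lemma~\ref{lem:split} embed as closed subgroups of $G_\pm$. So $G$ is the fundamental group of a graph of groups with vertex groups $G_\pm$, whose edge groups have closed images.

Replace each vertex group and each edge group by its quotient by $D_n$. By Proposition~\ref{prop:strict}, the edge maps remain injective, so we obtain a graph of finite $p$-groups. Let $G_n$ be its fundamental group. The map $G\to G/D_n(G)$ factors through $G_n$. Again by Proposition~\ref{prop:strict}, the map $G_n\to G/D_n(G)$ is injective on the vertex groups. Its kernel is therefore a free normal subgroup of $p$-power index, and so $G_n$ is residually $p$.

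Let $g\in G\setminus G_-$. It is represented by a reduced loop of positive length in the graph of groups. Being reduced means that finitely many elements of the vertex groups lie outside certain edge subgroups. Those subgroups are closed, so the loop remains reduced in $G_n$ for large $n$. Hence the image of $g$ in $G_n$ lies outside the image of $G_-$. The latter is finite, and so is closed in the residually $p$ group $G_n$. This shows that $G_-$ is closed in $G$.

By Proposition~\ref{prop:strict}, we have $D_n(G)\cap G_-=D_n(G_-)$. So the pro-$p$ topology of $G$ induces that of $G_-$. By induction, $P_{C'}$ embeds as a closed subgroup of $G_-$, and hence of $G$.
\end{proof}

We can now prove the theorems of the introduction.

\begin{proof}[Proof (of Theorem~\ref{thm:pure})]
Let $g\in P$ be nontrivial. It is represented by a loop in $\Sal(C)$ for some finite convex set $C$ containing the chamber $1$. So it is the image of a nontrivial element $g'\in P_C$. By Proposition~\ref{prop:resp}, we have $g'\notin D_n(P_C)$ for some $n$. By Proposition~\ref{prop:strict}, there is an $N$ such that $g\notin D_n(A_N)$. The group $A'=A_N$ contains $P$ and has finite index in $A$, and $A_N/D_n(A_N)$ is a finite $p$-group. This proves the first assertion, and shows that $P$ is residually $p$.

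The prime $p$ was arbitrary. By a theorem of Rhemtulla \cite{Rhe73}, a group that is residually $p$ for infinitely many primes $p$ is bi-orderable.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Let $g\in A$ be nontrivial. If $g\notin P$, then $g$ survives in a finite quotient of the residually finite group $W$. If $g\in P$, then Theorem~\ref{thm:pure} gives a finite index subgroup of $A$ that does not contain $g$.
\end{proof}

\end{document}
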